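\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\pt}{\mathrm{pt}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\fn}{\mathfrak n}\newcommand{\fm}{\mathfrak m}\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lead}{lead}

\begin{document}
\title[Gromov--Witten theory of uniruled threefolds]{Differential algebraicity of Gromov--Witten theory for uniruled threefolds}
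\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the genus zero Gromov--Witten potential of every smooth projective uniruled threefold is differentially algebraic. Its third derivatives are algebraic functions of a single matrix, which solves a closed first order system. We assume neither a toric or GIT presentation nor semisimplicity. The main step is that the nilradical of quantum cohomology has cube zero, which we prove by comparing quantum Steenrod operations with the geometry of based quasimaps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A mirror theorem replaces infinitely many Gromov--Witten invariants by a finite set of differential equations. The theorems of Givental \cite{Gi} and Lian--Liu--Yau \cite{LLY} do this for complete intersections under a convexity assumption. Wang \cite{Wa} removed that assumption for complete intersections in toric stacks; see also \cite{Gu,JSZ}. In all these results the equations are read off from a presentation of the target. It is natural to ask whether the genus zero theory of a projective variety obeys algebraic differential equations when no such presentation is given, as the Yukawa couplings studied in \cite{LY} do.

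Two general tools need no presentation, and each has a restriction. For a threefold, the reconstruction theorem of Kontsevich and Manin \cite{KM} reduces the even invariants to three-point invariants. These are finite in number for a Fano threefold, but not in general. Dubrovin \cite{Du} describes quantum cohomology by isomonodromy equations, provided that it is semisimple. Semisimplicity already fails for the product of $\PP^1$ with a minimal surface of general type.

In this paper we answer the question for all uniruled threefolds. This class contains every rationally connected threefold, and every smooth projective model of a conic bundle, of a del Pezzo fibration or of a $\Q$-Fano threefold.

\subsection{Main results and ideas of proof}
\subsubsection{The potential}
Let $X$ be a smooth connected complex projective variety, let $H=H^{\mathrm{ev}}(X;\Q)$, and let $r=\dim H$. Choose a basis $\phi_0=1,\dots,\phi_{r-1}=\pt$ of the integral lattice $H_\Z$, with $\phi_j\in H^{2d_j}$. Put $\tau=\sum_{d_j\neq1}\tau^j\phi_j$. The quantum part of the genus zero potential is
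\[
F=\sum_{\beta\neq0}\sum_{n\ge0}\frac{Q^\beta}{n!}\langle\tau,\dots,\tau\rangle_{0,n,\beta}\in\Lambda[[\tau]],
\]
where $\Lambda$ is the Novikov ring. Each $a\in H$ gives a derivation $\partial_a$, linear in $a$. It is defined by $\partial_{\phi_j}=\partial/\partial\tau^j$ for $d_j\ne1$, and by $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$ for $D\in H^2$. The big quantum product is given by
\[
(a\star b,c)=\int_Xabc+\partial_a\partial_b\partial_cF .
\]
Write $C_a$ for the operator $a\star$, and set $\Gr(\phi_j)=d_j\phi_j$. Let
\[
E=c_1(X)+\sum_{d_j\ne1}(1-d_j)\tau^j\phi_j,\qquad U=C_E .
\]
The dimension axiom gives the standard identity
\begin{equation}\label{eq:U}
\partial_aU=C_a+[C_a,\Gr].
\end{equation}
We call a series \emph{differentially algebraic} if the field generated over $\Q$ by it and all its derivatives has finite transcendence degree.

\begin{theorem}[Main Theorem]\label{thm:main}
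Let $X$ be a smooth projective uniruled threefold.
\begin{enumerate}
\item The nilradical $\fn$ of the algebra $(H\otimes\Frac\Lambda[[\tau]],\star)$ satisfies $\fn^3=0$.
\item Every derivative of $F$ of order at least three is algebraic over the field generated by the entries of $U$. In particular, \eqref{eq:U} is a closed system of algebraic differential equations for $U$.
\item $F$ is differentially algebraic. The transcendence degree is at most $r(r+1)$, where $r=2b_2(X)+2$.
\end{enumerate}
\end{theorem}

The expression for $C_a$ in terms of $U$ is explicit; see \eqref{eq:product}. Fix a very ample class $\omega$, and let $F_d$ be the part of $F$ with $\omega\cdot\beta=d$.

\begin{corollary}\label{cor:rec}
For $X$ as above, $F$ satisfies an equation $P(F,\partial_\omega F,\dots,\partial_\omega^mF)=0$, where $P$ is a nonzero polynomial with rational coefficients. One can choose $P$ so that this equation computes all $F_d$ recursively from finitely many of them.
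\end{corollary}

The theorem also has consequences for threefolds that are not uniruled. For an automorphism $g$ of a variety $Y$, let $F_Y^g$ be the potential of $Y$ with $\tau$ restricted to $g$-invariant classes and with $Q^{g_*\beta}$ identified with $Q^\beta$. We differentiate it only in invariant directions.

\begin{corollary}\label{cor:cover}
Let $Y$ be a smooth projective threefold, and let $g$ be an automorphism of finite order such that $Y/\langle g\rangle$ is uniruled. Then $F^g_Y$ is differentially algebraic.
\end{corollary}

This applies to every smooth cyclic cover of a uniruled threefold and to every smooth Weierstrass fibration over a surface, including the Calabi--Yau ones.

\subsubsection{Sketch of the proof of the main theorem}
Suppose that three nilpotent elements of the small quantum cohomology ring have a nonzero product. We reduce modulo a large prime $p$ and take the nilpotent parts of the $p$-curvature of the quantum connection. These are polynomials in the equivariant parameter $t$, and we show that they are divisible by $t^{p-r+1}$. The quantum Steenrod operations show that some product of three of them is nonzero and has degree at most $3p+3$. The exponents in this product therefore lie in an interval of length independent of $p$. Letting $p$ grow, we find that the quantum period of $X$ is a polynomial times one exponential.

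This is impossible for a uniruled variety. Suitable extremal coefficients of the quantum period are equivariant volumes of spaces of based quasimaps. They are positive, and their denominators involve only small primes, unlike the factorials in an exponential series.

A deformation argument then carries the relation $\fn^3=0$ to the big quantum product. Finally, a Frobenius algebra with $\fn^3=0$ is determined by its pairing, its idempotents and its socles, and we recover these from $U$.

\begin{remark}
In the semisimple case, parts (2) and (3) go back to Dubrovin \cite{Du}. The case where $U$ has a cyclic vector was studied by David and Hertling \cite{DH}. The local factors of quantum cohomology are the basis of the theory of atoms in \cite{KKPY}.

The idea of comparing $p$-curvature with quantum Steenrod operations is due to Lee \cite{Le}. Chen \cite{Ch} combined it with the work of Katz \cite{Ka} to study the singularity of the quantum connection, and our Lemma~\ref{lem:order} is a variant of Katz's regularity argument. Braverman \cite{Bra} treated $J$-functions of flag varieties as equivariant volumes of based quasimap spaces. The use of curves of least degree in \S\ref{sec:quasi} follows the argument of Koll\'ar and Ruan for symplectic uniruledness \cite{Ru}.
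\end{remark}

\begin{remark}
We treat genus zero, even cohomology and smooth varieties; stacks are not covered. We obtain differential equations, but no hypergeometric formula for their solution. We do not settle the question for arbitrary projective varieties, nor for arbitrary Calabi--Yau threefolds.
\end{remark}

\subsection{Outline}
Section~\ref{sec:back} recalls the quantum connection and the quantum Steenrod operations. Section~\ref{sec:quasi} studies the quantum period of a uniruled variety. In \S\ref{sec:p} we prove the nilpotency bound for the small quantum product, and in \S\ref{sec:big} we deduce the main theorem. Section~\ref{sec:cover} treats cyclic covers, and \S\ref{sec:ex} gives examples.

\medskip
\noindent\textbf{Notations.} Let $\Gamma=H_2(X;\Z)/\text{torsion}$ and $c_1=c_1(X)$. For a domain $S$, let $\Lambda_S$ be the ring of series $\sum_{\beta\in\Gamma}c_\beta Q^\beta$ with $c_\beta\in S$, supported on classes with $\beta=0$ or $\omega\cdot\beta>0$, and with finitely many terms of each $\omega$-degree. It is a domain. We put $\Lambda=\Lambda_\Q$, $K=\Frac\Lambda$, $\Lambda_p=\Lambda_{\F_p}$ and $H_p=H_\Z\otimes\F_p$. The \emph{constant term} of a series is its coefficient of $Q^0$. The small quantum product, which is $\star$ at $\tau=0$, is written $*$.

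\section{Background on quantum connections}\label{sec:back}

\subsection{The quantum period}
The operators $\nabla_D=t\partial_D+D*$, for $D\in H^2$, commute. They annihilate the section
\[
\sigma=\pt+\sum_{\beta\ne0}\sum_jQ^\beta\Big\langle\phi_j,\frac{\pt}{-t-\psi}\Big\rangle_{0,2,\beta}\phi^j ,
\]
where $\{\phi^j\}$ is the dual basis \cite{Gi}. We regard $\sigma$ as a power series $\sigma(y)$ in $y=1/t$. By the string equation, $(1,\sigma(-y))$ is the \emph{quantum period}
\[
G(y)=\sum_NG_Ny^N=1+\sum_{c_1\cdot\beta\ge2}a_\beta Q^\beta y^{c_1\cdot\beta},
\qquad a_\beta=\langle\pt\,\psi^{c_1\cdot\beta-2}\rangle_{0,1,\beta}.
\]
We use the grading $\deg\phi_j=d_j$, $\deg t=1$, $\deg Q^\beta=c_1\cdot\beta$. For a threefold, $\sigma$ is homogeneous of degree $3$. Together with $\nabla_{c_1}\sigma=0$, this gives
\begin{equation}\label{eq:ydir}
y\,\partial_y\sigma=(\Gr-3-y\,c_1*)\,\sigma .
\end{equation}

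\subsection{Quantum Steenrod operations}\label{subsec:qst}
Let $X$ be a threefold. By hard Lefschetz, $H$ is generated by $H^2$. Like every symplectic $6$-manifold, $X$ is semipositive. Hence the small quantum product is defined on $H_\Z\otimes\Lambda_\Z$; see \cite{MS}, and \cite{LT} for the comparison with the algebraic invariants.

Call a prime $p$ \emph{large} if $p>3r$, the group $H^*(X;\Z)$ has no $p$-torsion, and $H_p$ is generated by its degree two part. Call a series $\sum Q^\beta\Xi_\beta$, with $\Xi_\beta\in\End(H_p)[t^{\pm1}]$, \emph{admissible of degree $m$} if it is homogeneous of degree $m$ and is supported on classes with $c_1\cdot\beta\ge0$. An endomorphism of $H_p$ lowers degree by at most $3$, so such a series has degree at most $m+3$ in $t$. Call it \emph{horizontal} if it commutes with $\nabla_D$ for all integral $D$. The operator $D*$ is admissible of degree $1$, because the space of unmarked stable maps has virtual dimension $c_1\cdot\beta$.

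\begin{theorem}[Seidel--Wilkins \cite{SW}]\label{thm:SW}
For large $p$ there is an additive map $\Phi\colon H_p\otimes\Lambda_p\to\End(H_p)\otimes\Lambda_p[t]$ with the following properties.
\begin{enumerate}
\item $\Phi(fa)=f^p\Phi(a)$ for $f\in\Lambda_p$, and $\Phi(a*b)=\Phi(a)\Phi(b)$.
\item Every $\Phi(a)$ is horizontal.
\item $\Phi(\phi_j)$ is admissible of degree $pd_j$, with constant term $\pm t^{(p-1)d_j}\phi_j\cup$.
\end{enumerate}
\end{theorem}

Let us explain how this is read from \cite{SW}. The operator $\Phi(a)$ is their $Q\Sigma_a$, restricted to even cohomology, with the odd equivariant parameter set to zero. It is additive in $a$ after multiplication by $t$, and hence additive. Property (1) is their composition law (Proposition 4.8), and (2) is their Theorem 1.4. The constant term is cup product with the total Steenrod power, in which all higher reduced powers vanish since $2(p-1)>6$.

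The support condition in (3) comes from the construction. Each coefficient counts solutions of a Cauchy--Riemann equation for a fixed generic $J$, with an inhomogeneous term that may be taken arbitrarily small. By Gromov compactness, a class with nonzero count is a sum of classes of $J$-holomorphic spheres. In real dimension six, these have $c_1\ge0$ for generic $J$.

\section{Based quasimaps and the quantum period}\label{sec:quasi}

In this section $X$ is uniruled, of any dimension. A nonconstant map $f\colon\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. Its class then has $c_1\cdot\beta\geq2$. Let $\mathcal F\subset\Gamma$ be the monoid generated by the classes of free maps, and put
\[
N(d)=\max\{c_1\cdot\beta:\ \beta\in\mathcal F,\ \omega\cdot\beta\le d\}.
\]
This function is finite and nondecreasing. It is unbounded, since free maps exist. Call $d$ \emph{critical} if $N(d)>N(d-1)$.

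\begin{proposition}\label{prop:period}
Let $d$ be critical and let $N=N(d)$. Consider the classes $\beta$ with $c_1\cdot\beta=N$.
\begin{enumerate}
\item If $\omega\cdot\beta<d$, then $a_\beta=0$.
\item There is such a class with $\omega\cdot\beta=d$ and $a_\beta>0$.
\item If $\omega\cdot\beta=d$, then no prime $p>N/2$ divides the denominator of $a_\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
There is a proper closed subset $B\subset X$ containing the image of every nonconstant, non-free map $\PP^1\to X$ of degree at most $d$ \cite[II.3]{Ko}. Fix a general point $x\notin B$. Embed $X$ in $\PP^n$ by $\omega$, so that $x=[1:0:\dots:0]$. Let $c_1\cdot\beta=N$ and $e=\omega\cdot\beta\le d$.

\emph{Step 1: the quasimap space.} A genus zero stable map to $X\times\PP^1$ of class $(\beta,1)$ consists of a parametrized component $f\colon\PP^1\to X$ and some tails attached to it. Let $\mathcal G$ be the stack of such maps with no tail at $\infty$ and with $f(\infty)=x$. Its virtual dimension is $N$. Let $Z$ be the affine space of tuples $(P_0,\dots,P_n)$ of polynomials in $z$, with $P_0$ monic of degree $e$ and $\deg P_i<e$ for $i>0$.

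Givental's contraction (\cite{Gi}, \cite[Lemma 2.6]{LLY}) restricts to a proper morphism $\varphi\colon\mathcal G\to Z$. It records the map $f$, and replaces each tail by a common zero of the $P_i$ whose order is the degree of the tail. It is equivariant for the $\C^*$-action that rescales $z$. This action has positive weights on $Z$, and its only fixed point is $o=(z^e,0,\dots,0)$.

The fixed locus in $\mathcal G$ is the fibre over $x$ of $\overline{\mathcal M}_{0,1}(X,\beta)$. Its virtual normal bundle has Euler class $t(t-\psi)$. By virtual localization \cite{GP},
\begin{equation}\label{eq:volume}
\varphi_*[\mathcal G]^{\mathrm{vir}}=a_\beta\,t^{-N}[o]
\end{equation}
in the localized equivariant Chow group of $Z$.

\emph{Step 2: the dimension of the image.} Take a point of $\mathcal G$. Let $\beta'$ be the class of $f$, which is either constant or free. Let $m$ be the number of tails attached outside $f^{-1}(B)$. Each of these tails contains a nonconstant component that is not mapped into $B$, and such a component is free. Adding the classes of these $m$ components to $\beta'$ gives a class $\beta''\in\mathcal F$ with $\omega\cdot\beta''\le e$. Hence
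\begin{equation}\label{eq:count}
c_1\cdot\beta'+2m\le c_1\cdot\beta''\le N .
\end{equation}

The maps $f$ of class $\beta'$ with $f(\infty)=x$ form a smooth space of dimension $c_1\cdot\beta'$. For each of them, the set $f^{-1}(B)$ is finite. So the points of $\mathcal G$ with given $\beta'$ and $m$ have an image in $Z$ of dimension at most $c_1\cdot\beta'+m\le N-m$. If this dimension is $N$, then $m=0$ and $c_1\cdot\beta'=N$. Since $d$ is critical, this forces $\omega\cdot\beta'=d$. Then $e=d$, and there are no tails at all.

Thus $\dim\varphi(\mathcal G)\le N$, and the maps with tails have an image of smaller dimension. The locus of maps without tails is unobstructed, and $\varphi$ is injective on it. It follows that
\[
\varphi_*[\mathcal G]^{\mathrm{vir}}=\sum_W[W],
\]
where $W$ runs over the closures in $Z$ of the components of that locus. The sum is empty if $e<d$, which proves (1).

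\emph{Step 3: positivity.} We have $[W]=\nu(W)t^{-N}[o]$, where $\nu(W)$ is the degree of $\mathcal O(1)$ on the stack $[(W\setminus o)/\C^*]$; see \cite[\S4]{Bri}. Let $\mu$ be the least common multiple of the orders of the stabilizers on $W\setminus o$. Then $\mathcal O(\mu)$ descends to an ample line bundle on the coarse space. So $\mu^N\nu(W)$ is a positive integer. By \eqref{eq:volume}, $a_\beta=\sum_W\nu(W)$.

Choose $\beta\in\mathcal F$ attaining the maximum $N(d)$. Then $\omega\cdot\beta=d$. The class $\beta$ is represented by a union of free curves through $x$, and this union can be smoothed keeping $x$ on it \cite[II.7]{Ko}. So the sum is nonempty for this class, which proves (2).

\emph{Step 4: denominators.} It suffices to show that $2p\le N$ whenever a point of $\varphi(\mathcal G)\setminus o$ is fixed by the $p$-th roots of unity. If its map $f$ is nonconstant, then $f(z)=h(z^p)$. The map $h$ passes through $x$, so it is free, and $c_1\cdot\beta'\ge2p$. If $f$ is constant, then $P_0\neq z^e$, so $P_0$ has at least $p$ distinct roots and $m\ge p$. In both cases \eqref{eq:count} gives $2p\le N$.
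\end{proof}

\begin{corollary}\label{cor:period}
The quantum period of a uniruled variety is not of the form $e^{uy}P(y)$ with $u\in K$ and $P\in K[y]$.
\end{corollary}

\begin{proof}
Suppose that it is. By Proposition~\ref{prop:period}, $G$ is not a polynomial, so $u\ne0$. Then $N!\,G_N=u^NR(N)$ for a nonzero polynomial $R$ over $K$.

Let $K_0=\Frac\Q[\Gamma]$. Embed $K$ in $K_0((\epsilon))$ by $Q^\beta\mapsto Q^\beta\epsilon^{\omega\cdot\beta}$, and write $\lead$ for the leading coefficient. There is a nonzero polynomial $R_0$ over $K_0$ with $\lead R(N)=R_0(N)$ for all large $N$. Write $R_0(N)=b^{-1}\sum_\gamma\rho_\gamma(N)Q^\gamma$ as a finite sum, with $b\in\Z[\Gamma]$ and $\rho_\gamma\in\Z[N]$. Then
\[
N!\,\lead G_N=(\lead u)^N\,b^{-1}\sum_\gamma\rho_\gamma(N)Q^\gamma .
\]

Take $N=N(d)$ with $d$ critical and large, and let $p$ be a prime in $(N/2,N]$. We use the $p$-adic Gauss valuation on $K_0$. The elements $\lead u$ and $b$ are units, and $\lead G_N$ is integral by Proposition~\ref{prop:period}. Hence $p$ divides every $\rho_\gamma(N)$. By the prime number theorem, the product of these primes grows exponentially with $N$. This is impossible, because some $\rho_\gamma$ is a nonzero polynomial.
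\end{proof}

\section{Nilpotent elements and $p$-curvature}\label{sec:p}

Let $X$ be a threefold and $p$ a large prime. Let $\F$ be a separable closure of $\Frac\Lambda_p$, and put $w=t^p$. In this section $D$ denotes an integral class in $H^2$. The derivation $\partial_D$ extends uniquely to $\F$ and satisfies $\partial_D^p=\partial_D$. The \emph{$p$-curvature}
\[
\Psi_D=\nabla_D^p-t^{p-1}\nabla_D
\]
lies in $\End(H_p)\otimes\Lambda_p[t]$. It is horizontal and admissible of degree $p$, and its constant term is $-t^{p-1}D\cup$.

\subsection{Decomposition of the $p$-curvature}
The constant terms show that the vectors $\Phi(\phi_j)1$ are linearly independent over $\F((t^{-1}))$. So
\[
\mathcal C=\bigoplus_j\F\,\Phi(\phi_j)\subset\End(H_p)\otimes\F[t]
\]
is a commutative $\F$-algebra of dimension $r$, with unit $\Phi(1)=\mathrm{id}$. Its residue fields have degree less than $p$ over $\F$, so they equal $\F$. Thus $\mathcal C=\bigoplus_i\F\varepsilon_i\oplus\fn_{\mathcal C}$, where the $\varepsilon_i$ are the primitive idempotents and $\fn_{\mathcal C}$ is the nilradical. The commutator with $\nabla_D/t$ is a derivation of $\mathcal C$, so each $\varepsilon_i$ is horizontal.

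\begin{lemma}\label{lem:jordan}
We can write $\Psi_D=\sum_i\chi_{D,i}\,\varepsilon_i+N_D$, where $\chi_{D,i}\in\F[w]$ and
\[
N_D\in\big(\fn_{\mathcal C}\otimes\F[[w^{-1}]]\big)\cap\big(\End(H_p)\otimes\F[t]\big).
\]
The elements $N_D$ generate the nilradical of $\mathcal C\otimes\F((w^{-1}))$ as an ideal.
\end{lemma}

\begin{proof}
Let $\Xi\neq0$ be horizontal and admissible of degree $p$. Let $\beta$ have least $\omega$-degree in its support. Horizontality gives
\[
t(D'\cdot\beta)\,\Xi_\beta+[D'\cup,\Xi_\beta]=0
\]
for all integral $D'$. The commutator with $D'\cup$ is nilpotent, so $D'\cdot\beta\equiv0\pmod p$ for all $D'$. Hence $\beta=p\beta'$ with $c_1\cdot\beta'\ge0$.

Now $\Xi_\beta$ commutes with cup product by $H^2$, so it is cup product by $\Xi_\beta(1)$. By homogeneity, we can remove this term by subtracting an $\F_p$-linear combination of the series
\[
Q^{p\beta'}w^{1-d_j-c_1\cdot\beta'}\,\Phi(\phi_j),
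\]
which are again horizontal and admissible of degree $p$. Starting from $\Psi_D$ and repeating, we obtain
\[
\Psi_D\in\sum_jw^{1-d_j}\Lambda_p[[w^{-1}]]\,\Phi(\phi_j).
\]

A positive power of $w$ occurs here only in the coefficient of $\Phi(1)=\mathrm{id}$. This gives the decomposition, with $\chi_{D,i}\in\F((w^{-1}))$ and $N_D\in\fn_{\mathcal C}\otimes\F[[w^{-1}]]$. Since $\chi_{D,i}=\Tr(\Psi_D\varepsilon_i)/\operatorname{rank}\varepsilon_i$ is a polynomial in $t$, it lies in $\F[w]$. So $N_D$ is also a polynomial in $t$.

Choose monomials in the classes $D$ that form a basis of $H_p$. The same monomials in the $\Psi_D$ are linearly independent, as their constant terms show. So the $\Psi_D$ generate $\mathcal C\otimes\F((w^{-1}))$ as an algebra. Its quotient by the $N_D$ is therefore spanned by the $\varepsilon_i$, and is reduced.
\end{proof}

\begin{lemma}\label{lem:order}
$N_D$ is divisible by $t^{p-r+1}$.
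\end{lemma}

\begin{proof}
We work on one summand $V=\varepsilon_i(H_p\otimes\F[[t]])$, which is preserved by $\nabla_D$. On $V/tV$ the operator $\nabla_D$ is linear, and its $p$-th power has the single eigenvalue $\chi_{D,i}(0)$. So it has a single eigenvalue $\lambda$, with $\lambda^p=\chi_{D,i}(0)$. Taking the trace shows that $\lambda\in\F$.

Put $\theta=(\nabla_D-\lambda)/t$. By Jacobson's formula,
\begin{equation}\label{eq:theta}
\theta^p-\theta=t^{-p}N_D+\kappa,\qquad
\kappa=\frac{\chi_{D,i}-\lambda^p}{t^p}-\frac{\partial_D^{p-1}\lambda-\lambda}{t}\in t^{-1}\F[t].
\end{equation}
Let $0\ne v\in V$, and let $\theta^mv=\sum_{j<m}b_j\theta^jv$ be the shortest such relation over $\F((t))$. Then $m\le r$. We claim that all $b_j$ lie in $\F[[t]]$.

If not, the number $s=\max_j(-\ord_tb_j)/(m-j)$ is at least $1/r$. Adjoin a root of $t$ so that $t^s$ is defined, and let $\partial_D$ kill it. The lattice spanned by the vectors $(t^s\theta)^jv$, for $j<m$, is stable under $t^s\theta$. On the reduction of this lattice, $t^s\theta$ acts linearly by a companion matrix that is not nilpotent. Hence
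\[
t^{sp}(\theta^p-\theta)=(t^s\theta)^p-t^{s(p-1)}(t^s\theta)
\]
has a reduction that is not nilpotent. But by \eqref{eq:theta} its only eigenvalue is $t^{sp}\kappa$, whose order is at least $p/r-1>0$. This contradiction proves the claim.

The $\F[[t]]$-span of $v,\dots,\theta^{m-1}v$ is therefore stable under $\theta$. It lies in $t^{1-r}V$, so $(\theta^p-\theta)v\in t^{1-r}V$. Now \eqref{eq:theta} gives $N_Dv\in t^{p-r+1}V$.
\end{proof}

\subsection{The nilpotency bound}

\begin{theorem}\label{thm:small}
If $X$ is a uniruled threefold, then the nilradical of $(H\otimes K,*)$ has cube zero.
\end{theorem}

\begin{proof}
Suppose not. In characteristic zero the nilradical commutes with field extension. After clearing denominators, we thus find three nilpotent elements of $H_\Z\otimes\Lambda_\Z$ with nonzero product. The product remains nonzero modulo almost every prime. Since $\Phi$ is injective and multiplicative, $\fn_{\mathcal C}^3\ne0$ for almost every $p$. Fix such a large $p$.

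By Lemma~\ref{lem:jordan}, some product $\Pi=N_{D_1}N_{D_2}N_{D_3}$ is nonzero, and
\[
\Pi=\sum_jg_j\,\Phi(\phi_j),\qquad g_j\in\F[[w^{-1}]].
\]
Recall that $\Phi(\phi_j)$ has degree at most $pd_j+3$ in $t$. So there is a constant $g\in\F$ such that $\Pi-g\,\Phi(\pt)$ has degree at most $2p+3$.

By Lemma~\ref{lem:order}, $\Pi$ is a polynomial divisible by $t^{3p-3r+3}$. This exponent exceeds $2p+3$, so $g\ne0$. We conclude that
\begin{equation}\label{eq:gap}
\Phi(\pt)\ \text{ contains no power } t^k \text{ with }\ 2p+3<k<3p-3r+3 .
\end{equation}

We now return to characteristic zero. Consider the endomorphism
\[
M=\sum_\beta Q^\beta M_\beta,\qquad M(a)=(\sigma(-y),a)\,\sigma(y).
\]
It is horizontal, and $M_0=\pt\,\cup$. The equation $[\nabla_\omega,M]=0$ expresses $t(\omega\cdot\beta)M_\beta+[\omega\cup,M_\beta]$ in terms of coefficients of lower $\omega$-degree, by a formula with integer coefficients. Solving for $M_\beta$ requires division only by $t$ and by $\omega\cdot\beta$. The coefficients of $\Phi(\pt)$ satisfy the same recursion modulo $p$. So for $\omega\cdot\beta<p$, the matrix $M_\beta$ is $p$-integral, and the coefficient of $Q^\beta$ in $\Phi(\pt)$ is the reduction of $\pm t^{3p-3}M_\beta$.

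Fix $\beta$ and $k>3r-6$. By \eqref{eq:gap}, the coefficient of $y^k$ in $M_\beta$ vanishes modulo almost every prime, and hence vanishes. Therefore $M$ is a polynomial in $y$.

In particular $M(1)=G(y)\sigma(y)$ is a nonzero polynomial. So we can write $\sigma=hv$, where $v\in H\otimes K[y]$ has coprime entries and $h$ is a unit of $K[[y]]$. Equation \eqref{eq:ydir} becomes
\[
\frac{y\,\partial_yh}{h}\,v=(\Gr-3-y\,c_1*)\,v-y\,\partial_yv .
\]
The right side is a polynomial of degree at most $\deg v+1$. Since the entries of $v$ are coprime, $y\,\partial_yh/h$ is a polynomial of degree at most one. It vanishes at $y=0$, so $h=h(0)e^{uy}$ for some $u\in K$. Then $G(y)=(1,\sigma(-y))$ is a polynomial times $e^{-uy}$, contrary to Corollary~\ref{cor:period}.
\end{proof}

\section{Differential equations for the big quantum product}\label{sec:big}

We say that a smooth projective variety has \emph{property} (N) if the nilradical of $(H\otimes\Frac\Lambda[[\tau]],\star)$ has cube zero. The two propositions below hold in every dimension.

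Let $(A,\fm)$ be a local Frobenius algebra with $\fm^3=0$, over an algebraically closed field of characteristic zero. If $\fm\neq0$, its socle is a line that contains $\fm^2$. So $A$ has a basis $1,v_1,\dots,v_m,s$, with $m\ge0$, such that
\begin{equation}\label{eq:local}
v_iv_j=\delta_{ij}s,\qquad v_is=s^2=0 .
\end{equation}
In particular, $A$ is defined over $\Q$ as an algebra.

\subsection{From the small product to the big product}

\begin{proposition}\label{prop:big}
Suppose that $H$ is generated by $H^2$, and that the nilradical of $(H\otimes K,*)$ has cube zero. Then $X$ has property \textup{(N)}.
\end{proposition}

\begin{proof}
Let $R=\overline K[[\tau]]$, with maximal ideal $\ft$, and let $A=(H\otimes R,\star)$. By Nakayama's lemma, $H^2$ generates $A$. By \eqref{eq:local}, we have $A/\ft A\cong B\otimes\overline K$ for a $\Q$-algebra $B$. It suffices to show that $A\cong B\otimes R$.

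Define a symmetric $R$-trilinear map $T$ on $A$ by $(T(a,b,c),d)=\partial_a\partial_b\partial_c\partial_dF$ for $a,b,c,d\in H$. Put $T_d=T(d,\cdot,\cdot)$. Differentiating the associativity equation shows that $T(a\star b,c,d)+c\star T(a,b,d)$ is symmetric in $a,b,c$. Applying this twice gives the identity of Hertling and Manin \cite{HM}:
\begin{equation}\label{eq:HM}
T_{d\star d'}=d\star T_{d'}+d'\star T_d+\delta\xi,\qquad\xi=T(d,d',\cdot).
\end{equation}
Here $\delta\xi(a,b)=\xi(a\star b)-a\star\xi(b)-b\star\xi(a)$ is the coboundary of the linear map $\xi$. In any $R$-basis of $A$, the derivative $\partial_d$ of the structure constants differs from $T_d$ by a coboundary.

Suppose that in some basis the structure constants are $B_0+B_k$ modulo $\ft^{k+1}$. Here $B_0$ denotes the rational structure constants of $B$, and $B_k$ is homogeneous of degree $k\ge1$ in $\tau$. For $D\in H^2$, the derivation $\partial_D$ kills $B_0$ and preserves $\ft^k$. So $T_D$ is a coboundary modulo $\ft^k$. By \eqref{eq:HM}, the same holds for $T_d$ for every $d\in A$.

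Hence each $\partial B_k/\partial\tau^j$ is a coboundary for the product $B_0$. So is $B_k=k^{-1}\sum_j\tau^j\,\partial B_k/\partial\tau^j$. A change of basis congruent to the identity modulo $\ft^k$ therefore removes $B_k$. These changes of basis converge as $k\to\infty$, which gives $A\cong B\otimes R$.
\end{proof}

\subsection{Recovering the product from $U$}

\begin{proposition}\label{prop:alg}
If $X$ has property \textup{(N)}, then every derivative of $F$ of order at least three is algebraic over the field generated by the entries of $U$. The field generated by $F$ and all its derivatives has transcendence degree at most $r(r+1)$.
\end{proposition}

\begin{proof}
Let $L$ be an algebraic closure of $\Frac\Lambda[[\tau]]$. Let $k\subset L$ be the algebraic closure of the field generated by the entries of $U$. Decompose $H\otimes L=\bigoplus A_i$ into local algebras. The factor $A_i$ has unit $e_i$, maximal ideal $\fm_i$, character $\chi_i$ and projector $P_i$. Put $u_i=\chi_i(E)$.

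\emph{Step 1: the $u_i$ are distinct.} The derivative of a projector is off-diagonal, and $P_i$ commutes with $U$ and with each $C_a$. So differentiating $\Tr(P_iU)$ and using \eqref{eq:U} gives $\partial_au_i=\chi_i(a)$. The characters are distinct, so the $u_i$ are distinct. Thus the $A_i$ are the generalized eigenspaces of $U$. Both $A_i$ and $e_i=P_i1$ are defined over $k$.

\emph{Step 2: if $U=u_i$ on $A_i$, then $\fm_i^2=0$.} Differentiate the identity $P_i(U-u_i)P_i=0$ in a direction $a\in\fm_i$. By \eqref{eq:U}, we get $[P_i\Gr P_i,C_a]=C_a$ on $A_i$. For $a,b\in\fm_i$, the commutator with $C_aC_b=C_{a\star b}$ then equals both $2C_{a\star b}$ and $C_{a\star b}$. So $a\star b=0$.

\emph{Step 3: the product.} If $\fm_i=0$, the product on $A_i$ is determined by $e_i$. Otherwise let $s_i$ span the socle, normalized by $(s_i,e_i)=1$. Then $\chi_i=(s_i,\cdot)$. Since $\fm_i^2$ lies in the socle, we have for $a,b\in A_i$
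\begin{equation}\label{eq:product}
\begin{split}
a\star b={}&\chi_i(a)b+\chi_i(b)a-\chi_i(a)\chi_i(b)e_i\\
&+\big(a-\chi_i(a)e_i,\ b-\chi_i(b)e_i\big)\,s_i .
\end{split}
\end{equation}

It remains to see that the line spanned by $s_i$ is defined over $k$. If $\fm_i^2=0$, then $A_i$ is a plane, and this line is one of its two isotropic lines. If $\fm_i^2\ne0$, consider the quadratic form $((U-u_i)a,a)$ on $A_i$. It is nonzero by Step 2, and it vanishes on $\fm_i$ because $\fm_i^3=0$. So $(s_i,\cdot)$ is one of its linear factors. In both cases the line is defined over $k$.

We have shown that all $C_a$ have entries in $k$. By \eqref{eq:U}, the field $k$ is then stable under every $\partial_a$. So it contains all derivatives of $F$ of order at least three.

Since $U$ is self-adjoint, $k$ has transcendence degree at most $r(r+1)/2$. The series $F$ does not depend on $\tau^0$, so there are only $r(r+1)/2$ derivatives of order at most two to adjoin.
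\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Theorem~\ref{thm:small} and Proposition~\ref{prop:big}. Parts (2) and (3) then follow from Proposition~\ref{prop:alg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
The series $\partial_\omega^jF$ are algebraically dependent over $\Q$. Choose a relation $P$ of least total degree. Let $S_j$ be its $j$-th partial derivative, evaluated on these series. The $S_j$ are not all zero. Let $e$ be the least $\omega$-degree that occurs in them, and let $S_{j,e}$ be their parts of degree $e$.

For $d>e$, the part of degree $d+e$ of the relation expresses $\big(\sum_jS_{j,e}\,d^j\big)F_d$ as a polynomial in $F_1,\dots,F_{d-1}$. The factor in parentheses is nonzero for all but finitely many $d$.
\end{proof}

\section{Cyclic covers}\label{sec:cover}

We use Iritani's theorem on blow-ups \cite[Theorem 1.1 and Corollary 1.2]{Ir}; see also \cite{KKPY}. Let $S\subset W$ be a smooth centre of codimension $c\geq2$. The theorem says that, after an extension of coefficients and an invertible change of parameters, the big quantum cohomology algebra of $\mathrm{Bl}_SW$ is the product of that of $W$ and $c-1$ copies of that of $S$. Consequently $\mathrm{Bl}_SW$ has property (N) if and only if both $W$ and $S$ do.

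\begin{lemma}\label{lem:four}
Let $X$ be a smooth projective uniruled threefold. Then every smooth projective fourfold birational to $X\times\PP^1$ has property \textup{(N)}.
\end{lemma}

\begin{proof}
The small quantum cohomology of a product with $\PP^1$ is a tensor product \cite{Be}, and the factor coming from $\PP^1$ is semisimple. By Theorem~\ref{thm:small} and Proposition~\ref{prop:big}, the fourfold $X\times\PP^1$ has property (N).

For a surface $S$, apply Theorem~\ref{thm:small} to $S\times\PP^1$ and then Proposition~\ref{prop:big} to $S$. This shows that every surface has property (N). Points and curves have it because $r\le2$. The lemma now follows from weak factorization \cite{AKMW}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Let $\langle g\rangle$ act faithfully on $\PP^1$ by rescaling the coordinate $z$. Let $W$ be a projective resolution of $(Y\times\PP^1)/\langle g\rangle$ that is an isomorphism over the smooth locus. The general fibre of $W\to\PP^1/\langle g\rangle$ is a copy $\iota\colon Y\to W$ of $Y$. The image of $\iota^*$ is invariant under monodromy, and $W$ maps to $Y/\langle g\rangle$. So this image is exactly $H^*(Y;\Q)^g$.

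Choose a nonzero rational function $f$ on $Y$ that transforms by the same character as $z$. The function field of $W$ is $\C(Y)^g(z/f)$. So $W$ is birational to $(Y/\langle g\rangle)\times\PP^1$. By Lemma~\ref{lem:four} and Proposition~\ref{prop:alg}, the potential $F_W$ is differentially algebraic.

The class $[Y]$ is nef. On series supported on effective classes, setting $Q^\beta=0$ whenever $[Y]\cdot\beta>0$ is therefore a ring homomorphism that commutes with the derivations. It preserves algebraic relations. So the image $\overline F_W$ of $F_W$ is differentially algebraic.

If $[Y]\cdot\beta=0$, every stable map of class $\beta$ lies in a fibre. The normal bundle of $Y$ is trivial, so in genus zero the virtual class of $W$ restricts to that of $Y$. For $\gamma\in H^{\mathrm{ev}}(W)$ of positive degree, this gives
\[
\partial_{[Y]\gamma}\overline F_W=(\partial_{\iota^*\gamma}F_Y^g)(\iota^*\tau).
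\]
So the derivatives of $F^g_Y$ generate a field of finite transcendence degree.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The quartic threefold}
Let $h$ be the hyperplane class. By \cite{Gi}, the small quantum product satisfies
\[
(h+24Q)^4=256\,Q\,(h+24Q)^3 .
\]
So $H\otimes K\cong K\times K[x]/(x^3)$, and the exponent in Theorem~\ref{thm:main}(1) cannot be lowered, even for Fano threefolds. The quantum period is
\[
G=e^{-24Qy}\sum_{k\ge0}\frac{(4k)!}{(k!)^5}(Qy)^k .
\]
For $N=2,3,4,5$, the numbers $N!\,a_N$ are
\[
1944,\qquad 215808,\qquad 35295192,\qquad 5977566720 .
\]
Each is divisible by the primes in $(N/2,N]$, as Proposition~\ref{prop:period} requires.

\subsection{Large local factors}
Let $S$ be a surface with nef canonical class and $b_2(S)\ge2$. The small quantum cohomology of $S\times\PP^1$ over $\overline K$ is a product of two copies of the classical ring $H^{\mathrm{ev}}(S)$. By the proof of Proposition~\ref{prop:big}, the same holds for the generic big quantum product. These factors have the form \eqref{eq:local} with $m=b_2(S)$. The algebra is neither semisimple nor generated by $E$, so the descriptions in \cite{Du,DH} do not apply. The same factors appear in every blow-up of $S\times\PP^1$.

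\subsection{The quintic threefold}
For the quintic, the small product has $h^{*4}=0$ and $h^{*3}\ne0$. So the hypothesis of uniruledness cannot be dropped from Theorem~\ref{thm:small}. Here $G=1$, which is of the form found in \S\ref{sec:p}.

\end{document}
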